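\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\bx}{\mathbf x}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Bubbling along a prescribed mean curvature flow]{Bubbling along a prescribed mean curvature flow for the supercritical Fujita equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

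\begin{abstract}
Every smooth mean curvature flow of closed embedded submanifolds of codimension five in $\R^N$ is, on compact time intervals, the energy concentration set of positive solutions of $u_t=\Delta u+u^{7/3}$. In codimension $d\ge6$, with exponent $\frac{d+2}{d-2}$, the same holds for connected flows away from the path of one point, and in the whole space under a monotonicity condition. The main step is a Carleman estimate that controls the unboundedly many unstable modes of a tube of bubbles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

For $N\ge3$ and $p>\frac{N+2}{N-2}$, consider positive solutions of the Fujita equation
\begin{equation}\label{eq}
\pa_tu=\Delta u+u^p \quad\text{in } \R^N\times[0,T].
\end{equation}
Suppose that $|\nabla u|^2+u^{p+1}+|\pa_tu|^2$ is locally bounded in $L^1$ along a sequence of solutions. Energy may still be lost in the weak limit, and the loss is recorded by a defect measure. Wang and Wei \cite[Part 1]{WW} described this measure, building on the $\e$-regularity theory of Chou-Du-Zheng \cite{CDZ} and on the work of Lin-Wang \cite{LW} for harmonic map flows. Put $d=\frac{2(p+1)}{p-1}$, so that $p=\frac{d+2}{d-2}$. If $d$ is not an integer, the defect measure vanishes. If $d$ is an integer, it is carried by a set of codimension $d$, and together with the weak limit it forms a generalized Brakke flow.

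For integer $d$, the expected picture is a thin tube around a moving submanifold, with cross-section a rescaled Aubin-Talenti bubble
\[
U(y)=[d(d-2)]^{\frac\alpha2}(1+|y|^2)^{-\alpha},\qquad y\in\R^d,\quad \alpha=\frac{d-2}2 .
\]
The constructions of such tubes that we know of are of two kinds.
\begin{itemize}
\item Parabolic, with rotational symmetry. Finite-time blow-up on a fixed circle was obtained by del Pino-Musso-Wei \cite{dPMW}. For $d=4$, blow-up along a shrinking round sphere is treated by del Pino-Lai-Musso-Wei-Zhou \cite{dPLMWZ} and del Pino-Musso-Wei-Zhou \cite{dPMWZ}. The symmetry reduces these problems to a single bubble in $d$ variables.
\item Elliptic, without symmetry. For related boundary value problems, del Pino-Musso-Pacard \cite{dPMP}, del Pino-Mahmoudi-Musso \cite{dPMM} and Deng-Mahmoudi-Musso \cite{DMM} obtained bubbling along nondegenerate minimal submanifolds of the boundary. Their small parameter has to avoid resonant values, as in Mahmoudi-Malchiodi \cite{MM}.
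\end{itemize}
For the Allen-Cahn and Ginzburg-Landau equations, whose profiles are stable, smooth mean curvature flows are known to arise as limits; see de Mottoni-Schatzman \cite{dMS} and Jerrard-Soner \cite{JS}. The bubble $U$ is unstable, and to our knowledge the converse of the Wang-Wei theorem has remained open for every $d$.

\medskip
\noindent\textbf{Question.} \textit{Is a given smooth mean curvature flow of codimension $d$ the concentration set of a sequence of solutions of \eqref{eq}?}
\medskip

By a \emph{closed flow} we mean a smooth family of embeddings $F(\cdot,t):M\to\R^N$ with $\pa_tF=H$. Here $M$ is a closed manifold of dimension $k=N-d\ge1$, and $t$ ranges over an open interval $I$. We write $\Sigma_t=F(M,t)$, and $g$, $A$, $H$ for the induced metric, second fundamental form and mean curvature vector. A point near $\Sigma_t$ is written $x=F(s,t)+z$ with $z$ normal, and $\chi=\chi(|z|)$ is a cut-off function of a fixed tubular neighborhood. Put
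\[
\delta=\frac1{4d},\qquad \rho_\e=\min\{1,\e+\operatorname{dist}(x,\Sigma_t)\}.
\]
The answer is yes for all closed flows of codimension five.

\begin{theorem}\label{th1}
Let $d=5$, $p=\frac73$ and $N\ge6$. Given a closed flow of codimension five and $[0,T]\subset I$, there are a smooth function $\lambda_0>0$ on $M\times[0,T]$ and a constant $C$ with the following property. For every sufficiently small $\e>0$, equation \eqref{eq} has a positive smooth solution
\begin{equation}\label{form}
u_\e=\chi\,(\e\lambda_0)^{-\alpha}\,U\Big(\frac z{\e\lambda_0}\Big)+h_\e,
\qquad
|h_\e|+\rho_\e|\nabla h_\e|\le C\big(\e^{\alpha+\delta}\rho_\e^{2-d}+\e^{\alpha-1}\big)e^{-|x|}.
\end{equation}
\end{theorem}

For higher codimensions we need the constants
\begin{equation}\label{const}
c_d'=\frac{\int U^2}{\int Z_{d+1}^2},\qquad c_d=\frac{1+\alpha c_d'}{d},\qquad\text{where } Z_{d+1}=\alpha U+y\cdot\nabla U .
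\end{equation}

\begin{theorem}\label{th2}
Let $d\ge6$, $p=\frac{d+2}{d-2}$ and $N>d$. Consider a closed flow of codimension $d$, and let $[0,T]\subset I$.
\begin{itemize}
\item[(i)] Let $M$ be connected, let $s_0\in M$, and let $\mathcal O$ be any open neighborhood of the path $\{(F(s_0,t),t):t\in I\}$. There is a smooth $q\ge0$, supported in $\mathcal O$ and independent of $\e$, such that the conclusion of Theorem \ref{th1} holds for $\pa_tu=\Delta u+qu+u^p$. In particular, $u_\e$ solves \eqref{eq} outside $\mathcal O$.
\item[(ii)] Suppose that $\pa_t\lambda_0=\Delta_g\lambda_0+c_d|A|^2\lambda_0$ has a positive solution on $M\times I$ with
\begin{equation}\label{mono}
\pa_t\big(\lambda_0^{-2}g\big)<0,\qquad\text{that is,}\qquad (\pa_t\log\lambda_0)\,g+H\cdot A>0 .
\end{equation}
Then the conclusion of Theorem \ref{th1} holds for \eqref{eq} itself, with this $\lambda_0$.
\end{itemize}
\end{theorem}

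\begin{corollary}\label{cor}
\begin{itemize}
\item[(i)] Let $S_d=\int_{\R^d}|\nabla U|^2=\int_{\R^d}U^{p+1}$. For the solutions above, both $|\nabla u_\e(\cdot,t)|^2dx$ and $u_\e(\cdot,t)^{p+1}dx$ converge weakly to $S_d\,\cH^k\llcorner\Sigma_t$, uniformly in $t\in[0,T]$. When $q=0$, we also have
\[
\int_0^T\!\!\int_{\R^N}|\pa_tu_\e|^2\longrightarrow\frac{S_d}d\int_0^T\!\!\int_{\Sigma_t}|H|^2 .
\]
\item[(ii)] The hypothesis of Theorem \ref{th2}(ii) holds during the whole evolution of any closed embedded minimal submanifold of a round sphere. For a general closed flow, it holds on a short interval after any time at which $H\cdot A\ge0$. The latter is automatic for curves.
\end{itemize}
\end{corollary}

\begin{remark}
\begin{enumerate}
\item No symmetry, analyticity or nondegeneracy is assumed. The normal bundle may be nontrivial, and no small values of $\e$ are excluded.
\item By Theorem \ref{th2}(i), there is no local obstruction along a closed flow when $d\ge6$. We do not know whether $q$ can be removed for every flow.
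\item We do not treat $d=3,4$, where the equation for the scale is nonlocal, nor flows through singularities.
\end{enumerate}
\end{remark}

The difficulty comes from the positive eigenvalue $e_0$ of $\Delta+pU^{p-1}$. Formally, on a tube of width $\lambda\sim\e$, a perturbation with tangential frequency $\xi$ grows at the rate $e_0\lambda^{-2}-|\xi|_g^2$. So there are about $\e^{-k}$ unstable modes, and modes keep changing stability as $t$ varies. A mode that first grows and then decays can be integrated in both directions from the crossing time. The opposite order costs an exponentially large factor. Condition \eqref{mono} excludes that order; it is a strict form of the Nirenberg-Treves solvability condition \cite{NT}. We turn it into a right inverse of the linearized operator that is bounded uniformly in $\e$, by a Carleman estimate in the style of Agmon-Nirenberg \cite{AN}.

To arrange \eqref{mono}, we make the tube thicken quickly. In $\R^5$, a small solution $\Psi$ of the heat equation changes the scale of a bubble by the law $\dot\lambda=b\lambda^{1/2}\Psi$. This law is used by Fila-King \cite{FK} and Li-Wei-Zhang-Zhou \cite{LWZZ}, and with non-radial $\Psi$ by Harada-Zhang \cite{HZ}. On a tube it becomes the source term of a parabolic equation on $M$. For a suitable positive $\Psi$, an argument of Li-Yau type \cite{LY} then makes $\pa_t\log\lambda$ as large as we wish.

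The proof is arranged as follows. Section \ref{sec2} sets up an inner-outer gluing system, in the sense of Cort\'azar-del Pino-Musso \cite{CdPM} and D\'avila-del Pino-Wei \cite{DdPW}. Section \ref{sec3} computes the reduced equations and produces scales that satisfy \eqref{mono}. Section \ref{sec4} solves the gluing system up to any power of $\e$. Section \ref{sec5} removes the remaining error; this two-step strategy goes back to \cite{dMS,MM}. The three linear results used along the way are proved in Section \ref{sec6}.

\section*{Notations}

\begin{itemize}
\item Throughout, $d\ge5$ and $\e$ is small. Constants, including those in $\lesssim$, $\sim$ and $O(\cdot)$, do not depend on $\e$.
\item We fix $t_0<t_1<0<T<t_2$ with $J=[t_0,t_2]\subset I$. Normal coordinates are valid for $|z|\le3r_0$ and $t\in J$. The function $\chi$ equals $1$ for $|z|\le r_0$ and $0$ for $|z|\ge2r_0$. The region $|z|\ge r_0$ includes all points outside the tube.
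\item $\vartheta(x)\in(0,1]$ is smooth. It equals $1$ on a ball containing all the tubes, and $e^{-|x|}$ for large $|x|$.
\item $\langle y\rangle=(1+|y|^2)^{1/2}$, and $Z_j=\pa_{y_j}U$ for $1\le j\le d$.
\item $b=\frac32\int_{\R^5}U^{7/3}\big/\int_{\R^5}Z_6^2$.
\end{itemize}

\section{Approximate solution and gluing system}\label{sec2}

Let $q$ be smooth with compact support in $\R^N\times J$, and put $\cL=\pa_t-\Delta-q$. We study $\cL u=u^p$. Write $q_\Sigma(s,t)=q(F(s,t),t)$. For a function $\Psi(x,t)$, write
\[
\Psi_\Sigma(s,t)=\Psi(F(s,t),t)\ \text{ if } d=5,\qquad \Psi_\Sigma=0\ \text{ if } d\ge6 .
\]

\begin{definition}
A triple $(q,\Psi,\lambda_0)$, independent of $\e$, is \emph{admissible} if the following hold on $J$.
\begin{itemize}
\item $\cL\Psi=0$, $\Psi\sim\vartheta$, and every derivative of $\Psi$ is $O(\vartheta)$.
\item $\lambda_0>0$ is smooth, satisfies \eqref{mono}, and solves
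\begin{equation}\label{lam}
\pa_t\lambda_0=\Delta_g\lambda_0+\big(c_d|A|^2+c_d'q_\Sigma\big)\lambda_0+b\,\Psi_\Sigma\lambda_0^{1/2}.
\end{equation}
\end{itemize}
\end{definition}

The bounds on $\Psi$ hold whenever its initial value at $t_0$ satisfies them. This follows by using the barriers $e^{\pm Ct}\vartheta$ for $\Psi$ and, inductively, for its derivatives. Both theorems will follow from the next statement.

\begin{proposition}\label{main}
Given an admissible triple, for every small $\e$ the equation $\cL u=u^p$ has a positive smooth solution on $\R^N\times[0,T]$ of the form \eqref{form}.
\end{proposition}

\subsection{Normal coordinates}
Use local orthonormal normal frames $\nu_a(s,t)$ with $(\pa_t\nu_a)^\perp=0$, and write $x=F+z^a\nu_a$. Transition functions between such frames do not depend on $t$, so the normal bundles are identified with one bundle $\cN\to M$. Let $\omega_i$ be the skew matrices of the normal connection, and let $e_i=\pa_{s^i}-(\omega_iz)\cdot\nabla_z$. Then
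\[
|\nabla f|^2=|\nabla_zf|^2+G^{ij}e_if\,e_jf,\qquad G^{ij}=g^{ij}+O(|z|),\qquad dx=\mathcal J\,dz\,d\mathrm{vol}_g ,
\]
where $\mathcal J=\det(\delta_i^j-z\cdot A_i^j)$. Consequently
\[
\nabla_z\log\mathcal J=-H-(z\cdot A_{ij})A^{ij}+O(|z|^2),\qquad e_i\log\mathcal J=O(|z|).
\]
The time derivative at fixed $x$ is $\pa_t-H\cdot\nabla_z+O(|z|)e_i$, because $\pa_tF=H$. The terms $H\cdot\nabla_z$ therefore cancel in $\cL$. With $\Delta_G=|g|^{-1/2}e_i|g|^{1/2}G^{ij}e_j$, we get
\begin{equation}\label{Lf}
\cL=\pa_t-\Delta_z-\Delta_G+(z\cdot A_{ij})A^{ij}\cdot\nabla_z-q+O(|z|)e_i+O(|z|^2)\nabla_z .
\end{equation}
All coefficients are smooth and independent of $\e$. Let $\Delta_h$ be $\Delta_G$ with $g^{ij}$ in place of $G^{ij}$, and split
\begin{equation}\label{split}
\cL=-\Delta_z+\cD_0+\cD_1,\qquad \cD_0=\pa_t-\Delta_h+(z\cdot A_{ij})A^{ij}\cdot\nabla_z-q_\Sigma .
\end{equation}
The operator $\cD_0$ is defined on all of $\cN\times J$ and commutes with dilations of $z$.

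\subsection{Weighted classes}
On $\cN\times J$, let $\rho=(\e^2+|z|^2)^{1/2}$. For a positive weight $w$, an $\e$-dependent smooth function $f$ belongs to $S(w)$ if
\[
|\pa_t^i\pa_s^{\mathbf m}\pa_z^{\mathbf n}f|\le C_{i,\mathbf m,\mathbf n}\,\rho^{-|\mathbf n|}w\qquad\text{for all } i,\mathbf m,\mathbf n
\]
in a fixed finite set of trivializations. The same notation is used for functions and sections over $M\times J$.

On $\R^N\times J$, extend $\rho$ from $|z|\le2r_0$ so that $\rho\sim1$, with bounded derivatives, elsewhere. Thus $\rho\sim\rho_\e$. There, $f\in S(w)$ means that the estimates above hold for $|z|\le2r_0$, and that all derivatives of $f$ are $O(w)$ for $|z|\ge r_0$.

We use the following rules freely.
\begin{itemize}
\item $S(w)S(w')\subset S(ww')$.
\item If $f\in S(w)$ and $f\gtrsim w$, then $f^\sigma\in S(w^\sigma)$ for every real $\sigma$.
\item $\cD_0$ preserves $S(w)$. In the tube, $\cD_1$ maps $S(w)$ into $S(\rho w)$, by \eqref{Lf}.
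\end{itemize}

Set $\beta=d-5+\frac16$. Set $\nu=\frac13$ if $d=5$, and $\nu=0$ otherwise. The outer weight is
\[
w_{\rm o}=\e^{-\nu-\delta}\rho^{-\beta}\vartheta .
\]
On $\R^N\times J$ we have
\begin{equation}\label{wt}
\rho^{4-d}\lesssim\e^{2\delta}\rho^{2-d}+\e^{-1/2},\qquad
w_{\rm o}\lesssim\big(\rho^{4-d}+\e^{-3/4}\big)\vartheta,\qquad
\e^2\rho^{-4}w_{\rm o}\lesssim\e^{2\delta}\rho^{2-d}.
\end{equation}
For the first inequality, distinguish $\rho\le\e^\delta$ from $\rho>\e^\delta$. The second follows from $\rho\gtrsim\e$ if $d=5$; if $d\ge6$, distinguish $\rho\le\e^{2\delta}$ from $\rho>\e^{2\delta}$. The third holds because $\e^{2-\nu-\delta}\rho^{-7/6}\lesssim\e^{1/2-\delta}$.

\subsection{The ansatz}
With $u=\e^\alpha v$, the equation becomes $\cL v=\e^2v^p$. The unknown is $\bx=(a,\psi)$. Here $a=(a_0,a')\in S(1)$ consists of a function and a normal section over $M\times J$, and $\psi\in S(w_{\rm o})$. Put
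\[
\mu=\lambda_0+\e^\delta a_0,\qquad \zeta=\e^\delta a',\qquad y=\frac{z-\e\zeta}{\e\mu},\qquad W=\e^{2-d}\mu^{-\alpha}U(y).
\]
Then $-\Delta_zW=\e^2W^p$, $W\in S(\rho^{2-d})$ and $W\sim\rho^{2-d}$. Also $\langle y\rangle\sim\rho/\e$, and the change of variable $z\mapsto y$ preserves estimates of the above type.

\textbf{The inner problem.} On $\cN\times J$, define
\begin{equation}\label{H}
\cH=\cD_0W-p\e^2W^{p-1}\big(\e^{-1}\Psi_\Sigma+\chi\psi\big).
\end{equation}
By \eqref{wt}, $\cH\in S(\rho^{2-d})$. Let $\Pi$ be the $L^2(dz)$-orthogonal projection, in each fiber, onto the span of $\pa_\mu W$ and the $\pa_{\zeta^a}W$. These functions are square integrable since $d\ge5$, and $\Pi$ preserves $S(\rho^{2-d})$. We have
\[
\Delta_z+p\e^2W^{p-1}=(\e\mu)^{-2}\big(\Delta_y+pU^{p-1}\big).
\]
So Lemma \ref{inner}, applied in each fiber, gives $\phi=\phi[\bx]\in S(\rho^{4-d})$ with
\begin{equation}\label{phi}
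\big(\Delta_z+p\e^2W^{p-1}\big)\phi=\cH-\Pi\cH .
\end{equation}
The solution operator commutes with $O(d)$ and with derivatives in $(s,t)$ at fixed $y$. Hence $\phi$ is globally defined and has the stated regularity.

\textbf{The outer problem.} We take
\begin{equation}\label{v}
v=\chi(W+\phi)+\e^{-1}\Psi+\psi .
\end{equation}
By \eqref{wt},
\begin{equation}\label{small}
|\chi\phi|+|\psi|\le\tfrac12\big(\chi W+\e^{-1}\Psi\big),
\end{equation}
so $v>0$. From \eqref{split} and \eqref{phi} we obtain
\begin{equation}\label{res}
\cL v-\e^2v^p=\chi\,\Pi\cH+\cL\psi-\cG,
\end{equation}
where
\begin{equation}\label{G}
\begin{aligned}
\cG={}&\e^2\Big[v^p-\chi W^p-p\chi W^{p-1}\big(\phi+\e^{-1}\Psi_\Sigma+\chi\psi\big)\Big]\\
&-\chi\cD_1W-\chi(\cD_0+\cD_1)\phi-[\cL,\chi](W+\phi).
\end{aligned}
\end{equation}
The gluing system is thus $\Pi\cH=0$, $\cL\psi=\cG$.

\section{Reduced equations and the leading term of the scale}\label{sec3}

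\subsection{The projection of the inner error}

\begin{lemma}\label{proj}
We have $\Pi\cH=(\mathcal P-\mathcal R)\cdot(\pa_\mu W,\pa_\zeta W)$, where $\mathcal R\in S(\e^{2\delta})$ and
\[
\mathcal P(\mu,\zeta)=\Big(\pa_t\mu-\Delta_g\mu-(c_d|A|^2+c_d'q_\Sigma)\mu-b\Psi_\Sigma\mu^{1/2},\ \ \pa_t\zeta-\Delta^\perp\zeta-(\zeta\cdot A_{ij})A^{ij}\Big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the coefficient vector of $\Pi(p\e^2W^{p-1}\chi\psi)$. It lies in $S(\e^{2\delta})$ by the last inequality in \eqref{wt}.

For the other terms, use the variable $\hat z=z/\e$ and $\hat W=\mu^{-\alpha}U(y)$. Their sum is $\e^{2-d}(\cD_0\hat W-p\hat W^{p-1}\Psi_\Sigma)$; recall that $\Psi_\Sigma=0$ unless $d=5$. We have
\[
\pa_\mu\hat W=-\mu^{-\alpha-1}Z_{d+1}(y),\qquad \pa_{\zeta^a}\hat W=-\mu^{-\alpha-1}Z_a(y).
\]
The Gram matrix of these functions in $L^2(d\hat z)$ is diagonal and independent of $X=(\mu,\zeta)$. Differentiating it and permuting indices shows that all second derivatives of $\hat W$ in $X$ are orthogonal to all first derivatives. Since $\hat W$ is radial about $\zeta$,
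\[
(\pa_t-\Delta_h)\hat W=(\pa_t\mu-\Delta_g\mu)\pa_\mu\hat W+(\pa_t\zeta-\Delta^\perp\zeta)\cdot\pa_\zeta\hat W-g^{ij}\pa_X^2\hat W(\nabla_iX,\nabla_jX),
\]
and the last term has zero projection. Next, since $\hat z=\zeta+\mu y$,
\[
(\hat z\cdot A_{ij})A^{ij}\cdot\nabla_{\hat z}\hat W=-(\zeta\cdot A_{ij})A^{ij}\cdot\pa_\zeta\hat W+\mu^{-\alpha}(y\cdot A_{ij})A^{ij}\cdot\nabla U(y).
\]
The last term here is even in $y$, as are $\hat W$ and $\hat W^{p-1}$. These three terms therefore project only on $\pa_\mu\hat W$. Using $\int UZ_{d+1}=-\int U^2$, their inner products with $\pa_\mu\hat W$ are given by
\[
-\mu\frac{|A|^2}d\int(y\cdot\nabla U)Z_{d+1}=-c_d|A|^2\mu\int Z_{d+1}^2,
\]
\[
\int\hat W\pa_\mu\hat W=\mu\int U^2,\qquad p\int\hat W^{p-1}\pa_\mu\hat W=\alpha\mu^{\alpha-1}\int U^p .
\]
Division by $\int Z_{d+1}^2$ gives the formula.
\end{proof}

Equation \eqref{lam} says that $\mathcal P(\lambda_0,0)=0$. We now solve it with $\pa_t\log\lambda_0$ large.

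\subsection{A differential inequality}
Put $q_0=c_d|A|^2$. Let $f$ be a smooth solution on $M\times J$ of
\begin{equation}\label{f}
f_t=\Delta_gf+|\nabla f|^2+q_0+E(s,t,f),\qquad \kappa:=-\pa_fE\ge0 .
\end{equation}
Write $E_t$ and $\nabla_sE$ for derivatives at fixed $f$, and assume that $\nabla_sE=0$ wherever $\kappa=0$. Let $L_0=\pa_t-\Delta_g-2\nabla f\cdot\nabla$. Differentiating \eqref{f} and using Bochner's formula, we find
\begin{align*}
L_0f_t&=O\big(|\nabla^2f|+|\nabla f|^2+1\big)+E_t-\kappa f_t,\\
L_0|\nabla f|^2&=-2|\nabla^2f|^2+O\big(|\nabla f|^2+1\big)+2\nabla_sE\cdot\nabla f-2\kappa|\nabla f|^2 .
\end{align*}
The implied constants depend only on the flow. Let $L=L_0+\kappa$ and $Q=f_t-\theta|\nabla f|^2$, with $0<\theta\le\frac14$. Completing squares in $\nabla^2f$ and in $\nabla f$ gives
\begin{equation}\label{LY}
LQ\ge-C_\theta\big(1+|\nabla f|^2\big)+E_t-\theta\,\frac{|\nabla_sE|^2}{\kappa}.
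\end{equation}
The quotient is read as $0$ where $\kappa=0$, and $C_\theta$ depends only on $\theta$ and the flow. Moreover, for constants $\Lambda$ and $c$,
\begin{equation}\label{LX}
X=2\Lambda t+c-f\qquad\text{satisfies}\qquad LX=2\Lambda-q_0+|\nabla f|^2-E+\kappa X .
\end{equation}

\subsection{Admissible triples}

\begin{lemma}\label{adm5}
If $d=5$, every closed flow has an admissible triple with $q=0$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be large and $R=1+\max_{M\times J}|F|$. Let $\Psi$ solve the heat equation with
\[
\Psi(x,t_0)=\eta(x/n)\,e^{\Lambda t_0+\sqrt\Lambda x_1}+\vartheta(x)/n,
\]
where $\eta$ is a cut-off function equal to $1$ near $0$. As $n\to\infty$, $\Psi$ converges to $e^{\Lambda t+\sqrt\Lambda x_1}$ smoothly on compact subsets of $\R^N\times J$. We may therefore fix $n=n(\Lambda)$ so that $\Gamma=\log(b\Psi_\Sigma)$ satisfies
\[
\Gamma_t\ge\tfrac34\Lambda,\qquad|\nabla\Gamma|^2\le2\Lambda,\qquad|\Gamma-\Lambda t|\le R\sqrt\Lambda\qquad\text{on } M\times J.
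\]
For $f=\log\lambda_0$, equation \eqref{lam} is \eqref{f} with $E=e^{\Gamma-f/2}$ and $\kappa=E/2$.

Let $f_\pm=2\Lambda t\pm4R\sqrt\Lambda$. We have $E\le1$ at $f_+$, and $E\ge e^{R\sqrt\Lambda}\ge2\Lambda$ at $f_-$. So $f_+$ is a supersolution and $f_-$ is a subsolution. The solution with $f=f_-$ at $t_0$ exists on $J$, and $X=f_+-f$ lies in $[0,8R\sqrt\Lambda]$.

Take $\theta=\frac1{16}$. Then
\[
E_t-\theta|\nabla_sE|^2/\kappa=2\kappa\big(\Gamma_t-2\theta|\nabla\Gamma|^2\big)\ge\kappa\Lambda,\qquad LX\ge1+|\nabla f|^2-2\kappa .
\]
By \eqref{LY}, $Y=Q+C_\theta X$ satisfies $LY\ge\kappa(\Lambda-2C_\theta)\ge\kappa\Lambda/2$. At $t_0$ we have $Y\ge f_t=q_0+E\ge2\Lambda$. The maximum principle gives $Y\ge\Lambda/2$, and hence
\[
f_t\ge\tfrac12\Lambda-8C_\theta R\sqrt\Lambda .
\]
For large $\Lambda$ this exceeds $\max|H\cdot A|$, which proves \eqref{mono}.
\end{proof}

\begin{lemma}\label{adm6}
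In the setting of Theorem \ref{th2}(i), there is an admissible triple with $q\ge0$ supported in $\mathcal O$.
\end{lemma}

\begin{proof}
Let $\eta$ be a cut-off function on $M$ that equals $1$ near $s_0$ and has small support. Since $M$ is connected, there is a Morse function whose critical points all lie in the interior of $\{\eta=1\}$. After scaling it and adding a constant, we obtain $h\ge0$ with $|\nabla h|^2+\eta^2h\ge4$ on $M\times J$. Put $R=\max h$, and consider \eqref{f} with
\[
E=\sqrt\Lambda\,\eta^2(2\Lambda t-f),\qquad\kappa=\sqrt\Lambda\,\eta^2 .
\]
For large $\Lambda$, the function $2\Lambda t$ is a supersolution and $2\Lambda t-\sqrt\Lambda h$ is a subsolution. Let $f$ be the solution that agrees with the latter at $t_0$. Then $X=2\Lambda t-f$ lies in $[0,R\sqrt\Lambda]$, and
\[
E_t=2\Lambda\kappa,\qquad|\nabla_sE|^2/\kappa\le C_1\Lambda^{3/2},\qquad LX\ge\Lambda+|\nabla f|^2,
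\]
where $C_1=1+4R^2\max|\nabla\eta|^2$.

By \eqref{LY}, $Y=Q+(C_\theta+\theta C_1\sqrt\Lambda)X$ satisfies $LY\ge2\Lambda\kappa$. At $t_0$,
\[
Y\ge Q\ge\tfrac34\Lambda\big(|\nabla h|^2+\eta^2h\big)-C\sqrt\Lambda\ge2\Lambda .
\]
Hence $Y\ge2\Lambda$ on $M\times J$, and
\[
f_t\ge2\Lambda-\theta C_1R\Lambda-C_\theta R\sqrt\Lambda .
\]
Choose $\theta\le1/(C_1R)$ and then $\Lambda$ large. Then $\lambda_0=e^f$ satisfies \eqref{mono}.

Finally, let $q$ be $E(s,t,f(s,t))/c_d'$ times a cut-off function of $|z|$ with small support. Let $\Psi$ solve $\cL\Psi=0$ with initial value $\vartheta$. Then \eqref{lam} holds, and $q\ge0$ is supported in $\mathcal O$.
\end{proof}

\section{Solving the gluing system to any order}\label{sec4}

Fix an admissible triple. Let $\mathcal K$ be the linearization of $\mathcal P$ at $(\lambda_0,0)$. It is a linear parabolic system on $M\times J$ whose coefficients are smooth and independent of $\e$. Define
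\[
\cG_1=\mathcal Ka-\e^{-\delta}(\mathcal P-\mathcal R),\qquad\mathbf G(\bx)=(\cG_1,\cG).
\]
By Lemma \ref{proj},
\begin{equation}\label{PiH}
\Pi\cH=\e^\delta(\mathcal Ka-\cG_1)\cdot(\pa_\mu W,\pa_\zeta W).
\end{equation}
The gluing system now reads $(\mathcal Ka,\cL\psi)=\mathbf G(\bx)$. We use the classes
\[
\mathcal X_\sigma=S(\e^\sigma)\times S(\e^\sigma w_{\rm o}),\qquad
\mathcal Y_\sigma=S(\e^\sigma)\times S\big(\e^\sigma\rho^{-2}w_{\rm o}\vartheta^{p-1}\big).
\]

\begin{lemma}\label{Glem}
Let $\bx,\bx'\in\mathcal X_0$.
\begin{itemize}
\item[(i)] $\mathbf G(\bx)\in\mathcal Y_\delta$.
\item[(ii)] If $\bx'-\bx\in\mathcal X_\sigma$ with $\sigma\ge0$, then $\mathbf G(\bx')-\mathbf G(\bx)\in\mathcal Y_{\sigma+\delta}$.
\item[(iii)] The functions $V=p\e^2v^{p-1}$ and $V_0=p\e^2W^{p-1}$ satisfy $|V-V_0|\lesssim1$ for $|z|\le2r_0$, and $V\lesssim1$ for $|z|\ge r_0$.
\end{itemize}
\end{lemma}

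\begin{proof}
(i) Taylor's formula gives $\mathcal P-\e^\delta\mathcal Ka\in S(\e^{2\delta})$, so $\cG_1\in S(\e^\delta)$. Since $2+\beta>d-3$, it remains to show that
\begin{equation}\label{Gest}
\cG\in S\big((\rho^{3-d}+\e^{-\nu})\vartheta^p\big).
\end{equation}
The second line of \eqref{G} is supported in $|z|\le2r_0$ and lies in $S(\rho^{3-d})$.

Consider the first line. For $|z|\ge r_0$ we have $v\sim\e^{-1}\vartheta$ and $v\in S(\e^{-1}\vartheta)$. So $\e^2v^p\in S(\e^{2-p}\vartheta^p)$, and $\e^{2-p}\le\e^{-\nu}$. The other terms in this region are compactly supported and lie in $S(1)$.

For $|z|\le r_0$, put $f=v-W$. By \eqref{wt}, $f\in S(m)$ with $m=\rho^{4-d}+\e^{-1}$. The first line of \eqref{G} equals
\begin{equation}\label{Tay}
p(p-1)\e^2f^2\int_0^1(1-\theta)(W+\theta f)^{p-2}d\theta+p\e W^{p-1}(\Psi-\Psi_\Sigma).
\end{equation}
The last term lies in $S(\e\rho^{-3})$ if $d=5$, since then $\Psi-\Psi_\Sigma\in S(\rho)$. It lies in $S(\e\rho^{-4})$ if $d\ge6$. Both classes are contained in $S(\rho^{3-d})$.

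By \eqref{small}, $W+\theta f$ is comparable to $\rho^{2-d}+\theta\e^{-1}$ and lies in the corresponding class. Hence, uniformly in $\theta$, $(W+\theta f)^{p-2}\in S(m')$, where
\[
m'=\rho^{-1}+\e^{-1/3}\ \text{ if } d=5,\qquad m'=\rho^{d-6}\ \text{ if } d\ge6 .
\]
In the second case we used $p\le2$. Since $\rho\ge\e$, both cases give
\begin{equation}\label{mm}
\e^2m^2m'\lesssim\rho^{4-d}+\e^{-\nu},\qquad\e^2mm'\lesssim1 .
\end{equation}
The first inequality bounds the integral term in \eqref{Tay}, and \eqref{Gest} follows.

(ii) Suppose that $\bx$ depends smoothly on an additional parameter $\tau$, and include all powers of $\pa_\tau$ in the definition of the classes $S(w)$. The construction of $\phi$ and the proof of (i) are unchanged. Indeed, they use only the product and chain rules, fiber integrals, and the linear operator of Lemma \ref{inner}. Apply this to
\[
\bx_\tau=\bx+\tau\e^{-\sigma}(\bx'-\bx),\qquad0\le\tau\le\e^\sigma .
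\]
We get $\pa_\tau\mathbf G(\bx_\tau)\in\mathcal Y_\delta$ uniformly in $\tau$. Integration in $\tau$ gives (ii).

(iii) For $|z|\le r_0$, use the mean value theorem and the second inequality in \eqref{mm}. For $|z|\ge r_0$, we have $V\lesssim\e^{3-p}$ and $V_0\lesssim\e^2$.
\end{proof}

\begin{proposition}\label{approx}
For every $n$ there is $\bx\in\mathcal X_0$ such that $u_{\rm a}=\e^\alpha v$ satisfies
\[
|\cL u_{\rm a}-u_{\rm a}^p|\lesssim\e^n\vartheta^p\qquad\text{on }\R^N\times[t_1,t_2].
\]
\end{proposition}

\begin{proof}
Let $\eta(t)$ be smooth, equal to $0$ near $t_0$ and to $1$ on $[t_1,t_2]$. Put $\bx_0=0$, and define $\bx_{j+1}=(a^{(j+1)},\psi^{(j+1)})$ by
\[
\big(\mathcal Ka^{(j+1)},\cL\psi^{(j+1)}\big)=\eta\,\mathbf G(\bx_j),\qquad\bx_{j+1}|_{t=t_0}=0 .
\]
By parabolic regularity on $M$ and Lemma \ref{outer}, this linear problem maps data $\eta\mathcal Y_\sigma$ to solutions in $\mathcal X_\sigma$. Lemma \ref{Glem} and induction then give $\bx_{j+1}-\bx_j\in\mathcal X_{(j+1)\delta}$. For $j\ge1$ and $t\ge t_1$,
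\[
\big(\mathcal Ka^{(j)},\cL\psi^{(j)}\big)-\mathbf G(\bx_j)=\mathbf G(\bx_{j-1})-\mathbf G(\bx_j)\in\mathcal Y_{(j+1)\delta}.
\]
By \eqref{res}, \eqref{PiH} and $\rho\gtrsim\e$, the function $v$ built from $\bx_j$ satisfies
\[
|\cL v-\e^2v^p|\lesssim\e^{j\delta-d}\vartheta^p .
\]
Take $j$ large. Only finitely many steps are made, so no convergence is needed.
\end{proof}

\section{Completion of construction}\label{sec5}

\subsection{Proof of Proposition \ref{main}}
Let $\Omega=\R^N\times(t_1,t_2)$ and $Y=L^2(\Omega)\cap L^\infty(\Omega)$. Take $u_{\rm a}$ from Proposition \ref{approx}, with $n$ large. Put $\mathcal E=\cL u_{\rm a}-u_{\rm a}^p$. Then $\|\mathcal E/\vartheta\|_Y\lesssim\e^n$, since $\vartheta^{p-1}\in L^2$.

Note that $V=pu_{\rm a}^{p-1}$. Proposition \ref{Carl} gives a linear operator $\mathcal T$ on $L^2(\Omega)$, bounded uniformly in $\e$, with
\[
(\cL-V)(\vartheta\,\mathcal Tf)=\vartheta f .
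\]
Fix $\eta\in C_c^\infty((t_1,t_2))$ with $\eta=1$ near $[0,T]$. We have $|V|\lesssim\e^{-2}$. Interior parabolic estimates on cylinders of radius $\e$ therefore give
\begin{equation}\label{sup}
\|\mathcal Tf\|_{L^2(\Omega)}+\sup_{\R^N\times\operatorname{supp}\eta}\big(|\mathcal Tf|+|\nabla\mathcal Tf|\big)\lesssim\e^{-N-2}\|f\|_Y .
\end{equation}
Let $\mathcal Q(\varphi)=|u_{\rm a}+\varphi|^{p-1}(u_{\rm a}+\varphi)-u_{\rm a}^p-V\varphi$ and $\sigma=\min\{1,p-1\}$. For $|\varphi_1|,|\varphi_2|\le1$,
\[
|\mathcal Q(\varphi_1)-\mathcal Q(\varphi_2)|\lesssim\e^{-1}(|\varphi_1|+|\varphi_2|)^\sigma|\varphi_1-\varphi_2| .
\]
For $d=5$ this uses $u_{\rm a}^{1/3}\lesssim\e^{-1/2}$. Consider the map
\[
f\longmapsto\eta\,\vartheta^{-1}\big(\mathcal Q(\vartheta\,\mathcal Tf)-\mathcal E\big)
\]
on the ball $\|f\|_Y\le\e^{n-1}$. By \eqref{sup}, its Lipschitz constant is $O(\e^{\sigma(n-N-3)-N-3})$. It sends $0$ to an element of norm $O(\e^n)$. For $n$ large and $\e$ small, it is a contraction of the ball. Let $f$ be its fixed point.

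The function $u_\e=u_{\rm a}+\vartheta\,\mathcal Tf$ solves $\cL u=|u|^{p-1}u$ for $t$ near $[0,T]$. By \eqref{sup}, for large $n$,
\[
|u_\e-u_{\rm a}|+|\nabla(u_\e-u_{\rm a})|\le\e^\alpha\vartheta .
\]
By \eqref{small}, $u_{\rm a}\gtrsim\e^{\alpha-1}\vartheta$. So $u_\e$ is positive, and hence smooth.

Let $W_0$ be $W$ with $a=0$. Then $W-W_0\in S(\e^\delta\rho^{2-d})$. By \eqref{wt}, the terms $\chi\phi$, $\e^{-1}\Psi$ and $\psi$ lie in $S((\e^{2\delta}\rho^{2-d}+\e^{-1})\vartheta)$. Since $\e^\alpha W_0=(\e\lambda_0)^{-\alpha}U(z/(\e\lambda_0))$, we obtain \eqref{form}. \qed

\subsection{Proofs of Theorems \ref{th1} and \ref{th2}}
Theorem \ref{th1} follows from Lemma \ref{adm5} and Proposition \ref{main}. For Theorem \ref{th2}(i), use Lemma \ref{adm6} instead. For Theorem \ref{th2}(ii), let $\Psi$ solve the heat equation with initial value $\vartheta$. The triple $(0,\Psi,\lambda_0)$ is then admissible. \qed

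\subsection{Proof of Corollary \ref{cor}}
(i) Integrating \eqref{form} in normal coordinates shows that $\|\nabla h_\e\|_{L^2}+\|h_\e\|_{L^{p+1}}\lesssim\e^\delta$, uniformly in $t$. The derivatives $e_i$ of the leading term are $O(\e^\alpha\rho^{2-d})$, so their $L^2$ norms are $O(\e)$. Since $\mathcal J=1$ at $z=0$, the substitution $z=\e\lambda_0y$ gives both limits.

In particular, the energy $\int\big(\frac12|\nabla u_\e|^2-\frac1{p+1}u_\e^{p+1}\big)$ tends to $\frac{S_d}d\cH^k(\Sigma_t)$. The last assertion follows from the energy identity and $\frac d{dt}\cH^k(\Sigma_t)=-\int_{\Sigma_t}|H|^2$.

(ii) Work on each component of $M$. At any time $t_*$, the operator $\Delta_g+c_d|A|^2$ has a positive eigenfunction $\varphi$. Its eigenvalue is positive because $A\not\equiv0$. Let $\lambda_0$ be the solution with $\lambda_0(\cdot,t_*)=\varphi$. Then $\pa_t\log\lambda_0>0$ at $t_*$. If $H\cdot A\ge0$ at $t_*$, condition \eqref{mono} holds for a short time by continuity. For curves, $H\cdot A=|H|^2g\ge0$.

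A minimal submanifold of a sphere shrinks homothetically, with $H\cdot A=kr(t)^{-2}g$, where $r(t)$ is the radius. The solution $\lambda_0$ is then $\varphi$ times a function of $t$ with positive derivative. So \eqref{mono} holds at all times. \qed

\section{Linear theory}\label{sec6}

\subsection{The inner operator}
We use the nondegeneracy of the bubble \cite{BE}: the solutions of $\Delta\phi+pU^{p-1}\phi=0$ in $\dot H^1(\R^d)$ are the linear combinations of $Z_1,\dots,Z_{d+1}$.

\begin{lemma}\label{inner}
Suppose that $|\pa^{\mathbf n}h|\le C_{\mathbf n}\langle y\rangle^{2-d-|\mathbf n|}$ for all $\mathbf n$, and that $\int hZ_j=0$ for $1\le j\le d+1$. Then $\Delta\phi+pU^{p-1}\phi=h$ has a solution with
\[
|\pa^{\mathbf n}\phi|\le C_{\mathbf n}'\langle y\rangle^{4-d-|\mathbf n|}.
\]
Each $C'_{\mathbf n}$ is controlled by finitely many of the $C_{\mathbf m}$. The map $h\mapsto\phi$ is linear and commutes with $O(d)$.
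\end{lemma}

\begin{proof}
Let $X$ be the space of continuous functions with norm $\sup\langle y\rangle^{d-4}|\phi|$. Since $2<d-2<d$, the Newtonian potential $(-\Delta)^{-1}h$ lies in $X$. The operator $\mathcal B=(-\Delta)^{-1}pU^{p-1}$ improves both decay and regularity, so it is compact on $X$. We must solve
\[
(1-\mathcal B)\phi=-(-\Delta)^{-1}h .
\]
Elements of the kernel of $1-\mathcal B$ decay like $\langle y\rangle^{2-d}$ by iteration, and so lie in $\dot H^1$. The kernel is therefore spanned by the $Z_j$, and the range has codimension $d+1$.

Since $\mathcal BZ_j=Z_j$, the $d+1$ independent functionals $\phi\mapsto\int pU^{p-1}Z_j\phi$ vanish on the range, and hence define it. Their values on $(-\Delta)^{-1}h$ are $\int Z_jh=0$. Thus there is a unique solution on which these functionals vanish. Uniqueness gives linearity and equivariance. Elliptic estimates on balls of radius $\langle y\rangle/2$ give the bounds on derivatives.
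\end{proof}

\subsection{The outer operator}

\begin{lemma}\label{outer}
Let $f\in S(\rho^{-2-\beta}\vartheta)$ vanish for $t$ near $t_0$. The bounded solution of $\cL\psi=f$ with $\psi(\cdot,t_0)=0$ lies in $S(\rho^{-\beta}\vartheta)$.
\end{lemma}

\begin{proof}
Put $w=\rho^{-\beta}\vartheta$. Let $S'(w)$ be the class of functions with $|\pa_x^{\mathbf n}f|\le C_{\mathbf n}\rho^{-|\mathbf n|}w$ for all $\mathbf n$. Only spatial derivatives are involved here.

We first show that a source in $S'(\rho^{-2}w)$ gives a solution in $S'(w)$. Since $0<\beta<d-2$,
\[
-\Delta_z\rho^{-\beta}=\beta\big(d\e^2+(d-2-\beta)|z|^2\big)\rho^{-\beta-4}\gtrsim\rho^{-\beta-2}.
\]
By \eqref{split}, $\cL w\ge(c\rho^{-2}-C)w$ on $\R^N\times J$. So a multiple of $e^{Ct}w$ is a barrier, and $|\psi|\lesssim w$. On parabolic cylinders of radius $c\rho$, the functions $\rho$ and $w$ are comparable to constants. Interior estimates on these cylinders give $\psi\in S'(w)$.

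Now choose smooth vector fields $X_0,\dots,X_l$, independent of $\e$, as follows. The field $X_0=\pa_t+Y\cdot\nabla$ has $Y$ compactly supported, and near $\Sigma_t$ it is the time derivative in normal coordinates. The fields $X_1,\dots,X_l$ are spatial and compactly supported, and along $\Sigma_t$ they span $T\Sigma_t$. In the tube, the families $\{\pa_t,\pa_s,\rho\nabla_z\}$ and $\{X_j,\rho\nabla_x\}$ generate each other with coefficients in $S(1)$. Hence $f\in S(w)$ if and only if $X^{\mathbf i}f\in S'(w)$ for every product $X^{\mathbf i}$ of the $X_j$.

Each $[\cL,X_j]$ is a purely spatial operator of order at most two, with smooth bounded coefficients. Commuting such an operator with $X_j$ gives another one of the same kind. Therefore
\[
\cL X^{\mathbf i}\psi=X^{\mathbf i}f+\sum_{|\mathbf j|<|\mathbf i|}P_{\mathbf i\mathbf j}X^{\mathbf j}\psi
\]
with operators $P_{\mathbf i\mathbf j}$ of this kind. They map $S'(w)$ into $S'(\rho^{-2}w)$. For fixed $\e$, each $X^{\mathbf i}\psi$ is bounded and vanishes near $t_0$. Induction on $|\mathbf i|$ completes the proof.
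\end{proof}

\subsection{The linearization around the tube}
This is the only part of the construction that uses \eqref{mono}. No initial or final condition is imposed on the solution.

\begin{proposition}\label{Carl}
Let $(q,\Psi,\lambda_0)$ be admissible, let $\bx\in\mathcal X_0$, and let $V$ be as in Lemma \ref{Glem}. For small $\e$, there is a linear operator $\mathcal T$ on $L^2(\Omega)$, $\Omega=\R^N\times(t_1,t_2)$, such that $\|\mathcal T\|\lesssim1$ and
\[
(\cL-V)(\vartheta\,\mathcal Tf)=\vartheta f
\]
in the sense of distributions.
\end{proposition}

\begin{proof}
Let $dm$ be a smooth positive measure on $\Omega$ that equals $dz\,d\mathrm{vol}_{g(t)}\,dt$ for $|z|\le2r_0$ and $dx\,dt$ for $|z|\ge3r_0$. Norms, inner products and adjoints are taken in $L^2(dm)$. Let $P^\dagger$ be the formal adjoint of $P=\vartheta^{-1}(\cL-V)\vartheta$. It suffices to prove
\begin{equation}\label{adj}
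\|w\|\lesssim\|P^\dagger w\|\qquad\text{for } w\in C_c^\infty(\Omega).
\end{equation}
Indeed, the functional $P^\dagger w\mapsto\langle f,w\rangle$ is then bounded. Its Riesz representative in the closure of $P^\dagger C_c^\infty(\Omega)$ is the required $\mathcal Tf$.

For a large constant $K$, put
\[
\gamma(t)=e^{K(t-t_1)},\qquad P_K=P^\dagger+\gamma,\qquad\tn w^2=\int\big(\rho^2|\nabla w|^2+w^2\big)\,dm .
\]
We will prove that
\begin{equation}\label{goal}
K^{1/2}\tn w^2\le C\|P_Kw\|^2\qquad\text{for } K\ge K_0,
\end{equation}
with $C$ and $K_0$ independent of $\e$ and $K$. Since $P_K=e^{\int\gamma}P^\dagger e^{-\int\gamma}$, fixing $K$ then gives \eqref{adj}.

\textbf{Step 1: reduction in the tube.} Assume that $w$ is supported in $|z|\le2r_0$. Put $\ell=\pa_t\log\mu$ and
\[
D=\pa_t+\big(\ell(z-\e\zeta)+\e\,\pa_t\zeta\big)\cdot\nabla_z,\qquad\tilde D=D+\tfrac12\big(d\ell-|H|^2\big).
\]
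Then $Dy=0$. Since $V_0=p(\e\mu)^{-2}U(y)^{p-1}$, we have $DV_0=-2\ell V_0$. Since $\pa_td\mathrm{vol}_g=-|H|^2d\mathrm{vol}_g$, the operator $\tilde D$ is skew-symmetric. Define
\[
\mathsf S=-\Delta_z-\Delta_G-V_0+\gamma,\qquad\mathsf B=\tilde D-\ell .
\]
The operator $\mathsf S$ is symmetric. The remaining first-order terms in \eqref{Lf} have smooth coefficients that vanish at $z=0$, and $D-\pa_t=O(\rho)\nabla_z$. With Lemma \ref{Glem}(iii), this gives
\begin{equation}\label{pert}
\|P_Kw-(\mathsf S-\mathsf B)w\|\le C\tn w .
\end{equation}

Put $\Theta^2=\|\mathsf Sw\|^2+K\|\gamma^{1/2}w\|^2$. Test $\mathsf Sw$ against $\rho^2w$, and use $\rho^2V_0\lesssim1$, $|\nabla\rho|\lesssim1$ and $\gamma\ge1$. We obtain
\begin{equation}\label{low}
\tn w^2\le C\|\mathsf Sw\|\,\|w\|+C\|w\|^2\le CK^{-1/2}\Theta^2 .
\end{equation}

\textbf{Step 2: the commutator.} Write $|ew|^2=g^{ij}e_iw\,e_jw$. We have
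\[
[\nabla_z,\tilde D]=\ell\nabla_z,\qquad[e_j,\tilde D]=O(\rho)\nabla_z+O(1),\qquad DG^{ij}=2H\cdot A^{ij}+O(\rho).
\]
The last identity uses $\pa_tg_{ij}=-2H\cdot A_{ij}$. Integrating by parts, and using the skew-symmetry of $\tilde D$ and $D(\gamma-V_0)=K\gamma+2\ell V_0$, we find
\begin{align*}
\langle\mathsf Sw,\tilde Dw\rangle&=\int\Big[\ell\big(|\nabla_zw|^2-V_0w^2\big)-H\cdot A^{ij}e_iw\,e_jw-\tfrac K2\gamma w^2\Big]dm+O\big(\|ew\|\,\tn w\big),\\
\langle\mathsf Sw,\ell w\rangle&=\int\Big[\ell\big(|\nabla_zw|^2-V_0w^2\big)+\ell g^{ij}e_iw\,e_jw+\ell\gamma w^2\Big]dm+O\big(\|ew\|\,\tn w\big).
\end{align*}
The terms containing $V_0$ cancel in the difference:
\[
-\langle\mathsf Sw,\mathsf Bw\rangle=\int\Big[\big(\ell g^{ij}+H\cdot A^{ij}\big)e_iw\,e_jw+\big(\tfrac K2+\ell\big)\gamma w^2\Big]dm+O\big(\|ew\|\,\tn w\big).
\]
Now $\ell=\pa_t\log\lambda_0+O(\e^\delta)$. By \eqref{mono}, $\ell g+H\cdot A\ge cg$ with $c>0$. Young's inequality absorbs $\|ew\|$, and we get
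\[
\|(\mathsf S-\mathsf B)w\|^2\ge\|\mathsf Sw\|^2-2\langle\mathsf Sw,\mathsf Bw\rangle\ge\|\mathsf Sw\|^2+(K-C)\|\gamma^{1/2}w\|^2-C\tn w^2 .
\]
By \eqref{low}, the right-hand side is at least $\frac12\Theta^2$ for large $K$. Then \eqref{pert} and \eqref{low} give $\|P_Kw\|\ge\frac12\Theta$. A last use of \eqref{low} proves \eqref{goal} for such $w$.

\textbf{Step 3: the exterior region.} Assume that $w$ is supported in $|z|\ge r_0$. There $\rho\sim1$, and $P^\dagger=-\pa_t-\Delta+O(1)\nabla+O(1)$. Use Lebesgue measure, which is equivalent to $dm$, and take $\mathsf S=-\Delta+\gamma$ and $\mathsf B=\pa_t$. Then \eqref{pert} and \eqref{low} hold, and
\[
-2\langle\mathsf Sw,\mathsf Bw\rangle=K\|\gamma^{1/2}w\|^2 .
\]
Inequality \eqref{goal} follows as in Step 2.

\textbf{Step 4: patching.} For general $w$, apply the two cases to $\chi w$ and $(1-\chi)w$. The commutator $[P_K,\chi]$ is of first order, is independent of $K$, and is supported where $\rho\sim1$. So $\|[P_K,\chi]w\|\le C\tn w$, and
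\[
K^{1/2}\tn w^2\le C\|P_Kw\|^2+C\tn w^2 .
\]
Increasing $K_0$ gives \eqref{goal}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} S. Agmon, L. Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, Comm. Pure Appl. Math. 20 (1967).

\bibitem{BE} G. Bianchi, H. Egnell, A note on the Sobolev inequality, J. Funct. Anal. 100 (1991).

\bibitem{CDZ} K.-S. Chou, S.-Z. Du, G.-F. Zheng, On partial regularity of the borderline solution of semilinear parabolic problems, Calc. Var. Partial Differential Equations 30 (2007).

\bibitem{CdPM} C. Cort\'azar, M. del Pino, M. Musso, Green's function and infinite-time bubbling in the critical nonlinear heat equation, J. Eur. Math. Soc. 22 (2020).

\bibitem{DdPW} J. D\'avila, M. del Pino, J. Wei, Singularity formation for the two-dimensional harmonic map flow into $S^2$, Invent. Math. 219 (2020).

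\bibitem{dPLMWZ} M. del Pino, C.-C. Lai, M. Musso, J. Wei, Y. Zhou, New type II finite time blow-up for the energy supercritical heat equation, arXiv:2006.00716.

\bibitem{dPMM} M. del Pino, F. Mahmoudi, M. Musso, Bubbling on boundary submanifolds for the Lin-Ni-Takagi problem at higher critical exponents, J. Eur. Math. Soc. 16 (2014).

\bibitem{dPMP} M. del Pino, M. Musso, F. Pacard, Bubbling along boundary geodesics near the second critical exponent, J. Eur. Math. Soc. 12 (2010).

\bibitem{dPMW} M. del Pino, M. Musso, J. Wei, Geometry driven type II higher dimensional blow-up for the critical heat equation, J. Funct. Anal. 280 (2021).

\bibitem{dPMWZ} M. del Pino, M. Musso, J. Wei, Y. Zhou, Collapsing-tube type II blow-up for the energy-supercritical heat equation, arXiv:2607.16733.

\bibitem{dMS} P. de Mottoni, M. Schatzman, Geometrical evolution of developed interfaces, Trans. Amer. Math. Soc. 347 (1995).

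\bibitem{DMM} S. Deng, F. Mahmoudi, M. Musso, Concentration at submanifolds for an elliptic Dirichlet problem near high critical exponents, arXiv:1606.03666.

\bibitem{FK} M. Fila, J. R. King, Grow up and slow decay in the critical Sobolev case, Netw. Heterog. Media 7 (2012).

\bibitem{HZ} J. Harada, Q. Zhang, One-bubble solution with maximum points escaping to infinity for the energy-critical heat equation in $\R^5$, arXiv:2609.18370.

\bibitem{JS} R. L. Jerrard, H. M. Soner, Scaling limits and regularity results for a class of Ginzburg-Landau systems, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999).

\bibitem{LY} P. Li, S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, Acta Math. 156 (1986).

\bibitem{LWZZ} Z. Li, J. Wei, Q. Zhang, Y. Zhou, Long-time dynamics for the energy critical heat equation in $\R^5$, Nonlinear Anal. 247 (2024).

\bibitem{LW} F. Lin, C. Wang, The Analysis of Harmonic Maps and Their Heat Flows, World Scientific, 2008.

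\bibitem{MM} F. Mahmoudi, A. Malchiodi, Concentration on minimal submanifolds for a singularly perturbed Neumann problem, Adv. Math. 209 (2007).

\bibitem{NT} L. Nirenberg, F. Treves, On local solvability of linear partial differential equations, I and II, Comm. Pure Appl. Math. 23 (1970).

\bibitem{WW} K. Wang, J. Wei, Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation, arXiv:2101.07186.

\end{thebibliography}
\end{document}
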